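\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}

\title[A local limit theorem on $\ZZ\wr\ZZ$]{A local limit theorem for the random walk on $\ZZ\wr\ZZ$ and sharp Lifshitz tails in dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Wreath product; return probability; local limit theorem; Anderson model; Lifshitz tail; cogrowth}

\begin{document}

\begin{abstract}
Let $p_n$ be the probability that the simple random walk on the wreath product $\ZZ\wr\ZZ$ is at the identity after $n$ steps. We prove that $p_n\sim Cn^{1/6}(\log n)^{1/3}e^{-\Psi_*(n)}$ along even times, where $\Psi_*(n)$ is the minimum of an explicit function of one variable. A similar formula holds on $K\wr\ZZ$ for every infinite group $K$ of polynomial growth. Both results follow from an estimate, exact up to a factor $1+o(1)$, of the Lifshitz tail of the one-dimensional Anderson model. It applies to every single-site distribution that is regularly varying with positive index at its lower edge, in particular to the uniform distribution.
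\end{abstract}

\maketitle

\section{Introduction}

\subsection{About the model.}
Wreath products provide some of the simplest amenable groups of exponential growth, and their random walks are closely tied to diffusion among random traps. Let $K$ be a countable group with identity $e$. An element of $K\wr\ZZ$ consists of a position in $\ZZ$ and of a lamp with values in $K$ at each site, all but finitely many lamps being equal to $e$.

Fix $\alpha\in(0,1)$ and a symmetric probability measure $q$ on $K$. With probability $\alpha$, the walker moves to a uniformly chosen neighbour. Otherwise it multiplies the lamp at its position by an independent element of law $q$. We write $p_n$ for the probability that after $n$ steps the position and all the lamps are back in their initial state. The choice $K=\ZZ$, $q=\frac12(\delta_1+\delta_{-1})$, $\alpha=\frac12$ gives the simple random walk on $\ZZ\wr\ZZ$ with its standard generators.

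For finite lamp groups, the stretched exponential decay of return probabilities goes back to Varopoulos \cite{Va}. Revelle \cite{Re} found the equivalent $Cn^{1/6}e^{-cn^{1/3}}$ for a walk on $(\ZZ/2\ZZ)\wr\ZZ$. There the cost of resetting the lamps depends only on the range of the walker. When $K$ is infinite, it depends on the whole profile of local times. Pittet and Saloff-Coste \cite{PS} showed that $-\log p_{2n}$ is of order $n^{1/3}(\log n)^{2/3}$ on $\ZZ\wr\ZZ$, and large deviation methods give the leading constant for such walks (see also \cite{BK,SZ}). The sequence $(p_n)$ has been studied numerically in \cite{EG}. To our knowledge, no equivalent of $p_n$ itself was known.

The same gap exists for the Anderson model
$$(H\varphi)_j=(2+V_j)\varphi_j-\varphi_{j+1}-\varphi_{j-1},\qquad j\in\ZZ,$$
where the $V_j$ are independent copies of a finite random variable $V\ge0$. Its integrated density of states $N(E)$ is the almost sure limit of the proportion of eigenvalues at most $E$ of the restriction of $H$ to $\{1,\dots,n\}$; see \cite{CL}. Lifshitz \cite{Li} predicted that $N$ is exponentially small near the bottom of the spectrum. This has been proved on the logarithmic scale \cite{Si,BK}, and finer results exist for some continuum models \cite{Ko}. For distributions that start with a power law, Luck and Nieuwenhuizen \cite{LN} derived by non-rigorous methods, for the related harmonic chain, an expansion of $\log N$ to all orders in a logarithmic variable. Any fixed number of terms of such an expansion leaves an error in $\log N(E)$ of size $E^{-1/2}$, up to logarithms. Here we reduce the error to $o(1)$ for both problems.

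\subsection{The results.}
For $a\ge1$, let $\lambda(a)$ be the larger root of the equation $\lambda=\log(2\pi a\lambda)$, and set
$$\Psi_*(n):=\min_{E>0}\left\{\frac{nE}4+\frac1{2\sqrt E}\int_0^\pi\lambda\Big(1+\frac{\sin^2\theta}E\Big)\,d\theta\right\}.$$

\begin{thm}\label{thm:ZZ}{\bf Simple random walk on $\ZZ\wr\ZZ$.}
There is a constant $C\in(0,\infty)$ such that, as $n\to\infty$ along even integers,
$$p_n\sim C\,n^{1/6}(\log n)^{1/3}\,e^{-\Psi_*(n)}.$$
Moreover,
\begin{equation}\label{eq:expansion}
\Psi_*(n)=\Big(\frac{3\pi^2n}{16}\Big)^{1/3}\Big(\log n+\frac12\log\log n+\frac12\log\frac\pi{12}+o(1)\Big)^{2/3}.
\end{equation}
\end{thm}

In particular, $p_n$ has no equivalent of the form $Cn^g\exp(-cn^{1/3}(\log n)^{2/3})$.

We turn to the Anderson model. Put $\Lambda(s):=\EE e^{-sV}$, and assume that for some $\kappa\in(0,\infty)$,
\begin{equation}\label{eq:R}
\lim_{s\to\infty}\Lambda(cs)/\Lambda(s)=c^{-\kappa}\qquad\text{for all }c>0.\tag{R}
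\end{equation}
By Karamata's Tauberian theorem \cite{BGT}, this means that $v\mapsto\PP(V\le v)$ is regularly varying at $0$ with index $\kappa$.

Fix $a_0\ge1$ with $a_0\EE V>1$. For $a\ge a_0$, the function $\sigma\mapsto\sigma+\log\Lambda(a\sigma)$ is strictly convex, vanishes at $0$, is negative just to the right of $0$, and tends to $+\infty$. We denote its positive zero by $\sigma(a)$, so that
\begin{equation}\label{eq:sigma}
\EE\, e^{\sigma(a)(1-aV)}=1 .
\end{equation}
Define
$$\Phi(E):=\frac1{\sqrt E}\int_0^\pi\sigma\Big(a_0+\frac{\sin^2\theta}E\Big)\,d\theta,\qquad \Psi(t):=\min_{E>0}\{tE+\Phi(E)\}.$$

\begin{thm}\label{thm:Lif}{\bf Lifshitz tail.}
Under \eqref{eq:R}, there is a constant $C\in(0,\infty)$ such that
$$N(E)\sim C\,e^{-\Phi(E)}\qquad\text{as }E\downarrow0 .$$
\end{thm}

Thus there is no power prefactor and no oscillating factor. This contrasts with binary disorder, for which a periodic modulation was found in \cite{NL}.

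Our last statement concerns general lamp groups. Let $\zeta\in[-1,1]$ be distributed according to the spectral measure of $q$, that is, $\EE\zeta^j=q^{*j}(e)$ for all $j\ge0$. Take
\begin{equation}\label{eq:V}
V:=\frac{2(1-\alpha)}\alpha\,(1-\zeta).
\end{equation}
Then $\Lambda(s)$ is the return probability at time $s$ of the continuous-time walk on $K$ with step law $q$ and jump rate $2(1-\alpha)/\alpha$.

\begin{thm}\label{thm:K}{\bf General lamp groups.}
Assume that the variable \eqref{eq:V} satisfies \eqref{eq:R}. Then there is a constant $C\in(0,\infty)$ such that
$$p_n\sim C\,n^{1/6}(\log n)^{1/3}\,e^{-\Psi(\alpha n/2)}.$$
If $q^{*j}(e)=0$ for every odd $j$, this holds along even $n$, and $p_n=0$ for odd $n$. Otherwise it holds along all integers.
\end{thm}

\noindent\textbf{Remark.} Let $K$ have polynomial growth of degree $D\ge1$, and let the support of $q$ be finite and generate $K$. The local limit theorem of Alexopoulos \cite{Al} says that the $j$-step return probability for $\frac12(\delta_e+q)$ is equivalent to $cj^{-D/2}$. Hence \eqref{eq:R} holds with $\kappa=D/2$.

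The constants $C$ above are obtained as limits, and we have no closed form for them. We do not treat arbitrary generating sets of $\ZZ\wr\ZZ$.

\subsection{Outline of the proof.}
Following a classical method of Schmidt \cite{Sc}, we write $N(E)$ as the rate at which a Markov chain crosses an interval of length $\ell\approx\pi/\sqrt E$. Near a point $y$ of this interval, the chain resembles a random walk with steps $1-a(y)V$, where $a(y)\approx\sin^2(\sqrt Ey)/E$. By \eqref{eq:sigma}, advancing one unit against the drift costs a factor $e^{-\sigma(a(y))}$. Multiplying these factors gives $e^{-\Phi(E)}$.

Two points need care. First, the error of this approximation at distance $d$ from the ends is of order $1/d$, which is not summable. We show that its main part is the derivative of a function of $a(y)$, so that it cancels between the two halves of the interval. What remains is $d^{-2}$ up to logarithms, and only produces boundary constants.

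Second, a chain that succeeds in crossing advances by almost exactly $1$ at each step, so that it might remember its position modulo $1$. However, each step carries a fluctuation of size $1/\log d$, and many independent such fluctuations erase this memory. We prove this with the coupling of Ornstein \cite{Or}.

Section 2 contains the proof of Theorem \ref{thm:Lif}. Theorem \ref{thm:K} is deduced in Section 3, and Theorem \ref{thm:ZZ} in Section 4, which ends with two further applications. The elementary properties of $\sigma$ and $\Phi$ are proved in the appendix.

\section{The Lifshitz tail: Proof of Theorem \ref{thm:Lif}}

In this section $\omega>0$ is small, and
$$E=2-2\cos\omega,\qquad \ell:=\pi/\omega,\qquad d(y):=1+\min(y,\ell-y)\quad(0\le y\le\ell).$$
The constants $c$, $C$ and those implicit in $O(\cdot)$ never depend on $\omega$.

\subsection{A first reduction.}
For $v\ge0$, let $g_v$ be the increasing homeomorphism of $\RR$ which fixes $0$, commutes with translation by $\ell$, and satisfies
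$$\cot(\omega g_v(y))=\cot(\omega y)+\frac v{\sin\omega},\qquad 0<y<\ell .$$
We have $g_v(y)\le y$, and $g_v(y)$ is nonincreasing in $v$. As $\omega\to0$, $g_v(y)\to y/(1+vy)$ locally uniformly on $[0,\infty)$. Consider the Markov chain
$$Y_j:=1+g_{V_j}(Y_{j-1}),\qquad j\ge1 .$$
The integer $\lfloor Y_j/\ell\rfloor$ never decreases. We call a step at which it increases a \emph{crossing}. Just after a crossing, $Y_j\in[0,1)$ modulo $\ell$.

Set $D:=y-g_v(y)$. The addition formulas give
\begin{equation}\label{eq:tan}
\tan(\omega D)=\frac{v\sin^2(\omega y)}{\sin\omega+v\sin(\omega y)\cos(\omega y)},\qquad 0\le\omega D<\frac\pi2,
\end{equation}
whenever the denominator is positive. In particular $D\le\frac12$ if $v\le1/(8d(y)^2)$. Since $\PP(V\le v)>0$ for every $v>0$, we obtain the following property.

\medskip
\noindent{\bf (E)} For each $R$ there is $c(R)>0$ with the following property. Started in one of the intervals $[0,R]$ and $[\ell-R,\ell)$, with probability at least $c(R)$ the chain advances by at least $\frac12$ at every step until it leaves that interval.

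\medskip
\noindent In particular, the exit times of these intervals have geometric tails, uniformly in $\omega$.

The chain $Y$ modulo $\ell$ is a Feller chain on a circle. Let $\nu_\omega$ be one of its invariant probability measures, viewed as a measure on $[0,\ell)$. Given $A\ge1$, let $f(y)$ be the probability that the chain started at $y$ reaches $[\ell,\infty)$ before $[0,A]$, time $0$ included. The function $f$ vanishes on $[0,A]$ and is harmonic for the chain on $(A,\ell)$. It is nondecreasing, because the maps $g_v$ are increasing.

\begin{lem}\label{lem:red}
$N(E)$ is the probability that a given step of the stationary chain is a crossing. Moreover $N(E)\le1/\ell$, and for $\ell>A+1$,
$$N(E)=\int_{[0,A]}\EE f(1+g_V(y))\,\nu_\omega(dy).$$
\end{lem}

\begin{proof}
The function $\rho(x):=\sin(\omega(x+1))/\sin(\omega x)=\cos\omega+\sin\omega\cot(\omega x)$, with values in $\RR\cup\{\infty\}$, satisfies
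$$\rho(x+1)=2-E-1/\rho(x),\qquad \rho(g_v(x))=\rho(x)+v .$$
Let $\varphi$ solve $H\varphi=E\varphi$ with $\varphi_0=0$ and $\varphi_1=1$, and take $Y_0=1$. By induction, $\varphi_{j+1}/\varphi_j=\rho(Y_j-1)$ for $j\ge1$. This ratio belongs to $(-\infty,0]$ exactly when step $j$ is a crossing. By Sturm's oscillation theorem, $Y_n/(n\ell)\to N(E)$ almost surely. The limit does not depend on $Y_0$, since the maps are increasing and commute with translation by $\ell$. This proves the first claim. The second follows from $Y_n\le Y_0+n$.

Call $j$ a departure time if it is the last time before some crossing at which the chain modulo $\ell$ lies in $[0,A]$. Departures and crossings alternate, so they have the same frequency. The integral in the statement is the stationary probability that $0$ is a departure time.
\end{proof}

\begin{lem}\label{lem:nu}
As $\omega\to0$, the measure $\nu_\omega$ converges weakly to the unique invariant probability measure $\nu_0$ of the chain $y\mapsto1+y/(1+Vy)$ on $[0,\infty)$.
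\end{lem}

\begin{proof}
Choose $B$ with $\PP(V\ge2/B)>0$. If $0<y\le\ell-B$ and $v\ge2/B$, then
$$\sin\omega\cot(\omega g_v(y))\ge v-\sin\omega\cot(\omega B)\ge 1/B\ge\sin\omega\cot(\omega B),$$
and so $g_v(y)\le B$. The chain rises by at most $1$ per step, hence for every $m$,
$$\nu_\omega((B+m,\ell))\le\PP(V<2/B)^m+m\,\nu_\omega((\ell-B,\ell)).$$
By (E) and Lemma \ref{lem:red}, $\nu_\omega((\ell-B,\ell))\le CN(E)\to0$. Thus $\nu_\omega$ is tight as $\omega\to0$, and its limit points are invariant for the limiting chain. That chain enters $[1,\infty)$ in one step, and there its maps contract distances by the factor $(1+V)^{-2}$. Its invariant probability is therefore unique.
\end{proof}

\subsection{An approximately harmonic function.}
For $a\ge a_0$, write
$$\sigma=\sigma(a),\qquad u:=aV,\qquad \xi:=1-u,\qquad \langle X\rangle:=\EE[e^{\sigma\xi}X].$$
By \eqref{eq:sigma}, $\langle\cdot\rangle$ is the expectation under a probability measure, which we call the \emph{tilted law}. A dot denotes differentiation with respect to $\log a$. We set
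\begin{equation}\label{eq:b}
b(a):=-\frac{\langle\sigma u^2+\dot\sigma\xi^2\rangle}{2\langle\xi\rangle}.
\end{equation}
The next lemma is proved in the appendix.

\begin{lem}\label{lem:sigma}
\begin{itemize}
\item[(i)] As $a\to\infty$, $\sigma\sim\kappa\log a$ and $\langle\xi\rangle\to1$.
\item[(ii)] Under the tilted law, $\sigma u$ converges in distribution to a Gamma variable of parameter $\kappa$, and $\langle e^{\sigma u/2}\rangle$ is bounded.
\item[(iii)] The functions $\dot\sigma$, $\ddot\sigma$, $b$ and $\dot b$ are bounded on $[a_0,\infty)$.
\end{itemize}
\end{lem}

For $y\in[0,\ell]$, put $a(y):=a_0+\sin^2(\omega y)/E$ and $r(y):=\log a(y)$. With $d=d(y)$, we have $a(y)\asymp d^2$, $r'=O(1/d)$ and $r''=O(1/d^2)$. Define
$$\Theta(y):=\int_0^y\big(\sigma(a(x))+b(a(x))\,r'(x)\big)\,dx,\qquad h(y):=e^{\Theta(y)-\Theta(\ell)}.$$
The integral of the second term is a function of $a(y)$, and $a(\ell)=a(0)$. Since $\sqrt E/\omega=1+O(\omega^2)$, it follows that
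\begin{equation}\label{eq:Thetal}
\Theta(\ell)=\int_0^\ell\sigma(a(x))\,dx=\frac{\sqrt E}\omega\,\Phi(E)=\Phi(E)+o(1).
\end{equation}
As $\omega\to0$, we have $a(y)=a(\ell-y)\to a_0+y^2$, so that $\Theta(y)$ and $h(\ell-y)$ converge locally uniformly in $y\ge0$. Finally, $\Theta'\ge1$ where $d$ exceeds a constant, and $|\Theta'|\le C$ elsewhere. Hence
\begin{equation}\label{eq:back}
h(y')\le Ce^{-(y-y')}h(y),\qquad 0\le y'\le y\le\ell .
\end{equation}

\begin{lem}\label{lem:step}
If $d=d(y)$ is large enough and $u=a(y)V\le3\log^2d$, then
$$1+g_V(y)-y=\xi+\tfrac12u^2r'(y)+O(d^{-2}\log^6d).$$
\end{lem}

\begin{proof}
We have $\omega=O(1/d)$ and $\omega\sin\omega=E(1+O(d^{-2}))$. After division by $\sin\omega$, the numerator in \eqref{eq:tan} is $\omega u(1+O(d^{-2}))$, and the denominator is $1+\frac12ur'(1+O(d^{-2}))$. Expanding the quotient and the arctangent gives $D=u-\frac12u^2r'+O(d^{-2}\log^6d)$.
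\end{proof}

Let $\gamma(y):=\int_0^yd(x)^{-3/2}dx$, which is at most $4$, and set $h_\pm:=he^{\mp\gamma}$.

\begin{lem}\label{lem:barrier}
If $d(y)$ is large enough, then
$$\EE h_+(1+g_V(y))\le h_+(y),\qquad \EE h_-(1+g_V(y))\ge h_-(y).$$
\end{lem}

\begin{proof}
Write $y_1=1+g_V(y)$, $\Delta=y_1-y$ and $U=\log^2d$. All coefficients are evaluated at $y$.

Suppose first that $u\le U$. Then $|\Delta|\le2U$. Taylor's formula, Lemma \ref{lem:sigma} and Lemma \ref{lem:step} give
\begin{align*}
\Theta(y_1)-\Theta(y)&=\sigma\Delta+\tfrac12\dot\sigma r'\Delta^2+br'\Delta+O(U^3d^{-2})\\
&=\sigma\xi+r'X+O(U^4d^{-2}),
\end{align*}
where $X:=\frac12(\sigma u^2+\dot\sigma\xi^2)+b\xi=O(U^3)$. Similarly, $\gamma(y_1)-\gamma(y)=d^{-3/2}\xi+O(U^2d^{-2})$. Therefore
$$\frac{h_\pm(y_1)}{h_\pm(y)}=e^{\sigma\xi}\big(1+r'X\mp d^{-3/2}\xi+O(U^6d^{-2})\big).$$
By \eqref{eq:b}, $\langle X\rangle=0$. By Lemma \ref{lem:sigma}(ii), $\langle(1+|X|+|\xi|)\mathbf 1_{\{u>U\}}\rangle=O(d^{-2})$.

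Suppose now that $u>U$. Lemma \ref{lem:step} and monotonicity in $V$ give $y_1\le y-U/2$. By \eqref{eq:back}, $h_\pm(y_1)/h_\pm(y)\le Ce^{-U/2}=O(d^{-2})$.

Adding the two contributions, we get
$$\EE h_\pm(y_1)/h_\pm(y)=1\mp\langle\xi\rangle d^{-3/2}+O(U^6d^{-2}),$$
and the second term dominates the error when $d$ is large.
\end{proof}

\subsection{Scheme of the proof.}
We now fix $A$ so large that Lemma \ref{lem:barrier} holds when $d(y)\ge A$. We also require that $\nu_0([0,A])>0$ and that $A$ is not an atom of $\nu_0$. From here on, constants may depend on $A$. We study the ratio
$$w:=f/h$$
through the following propositions.

\begin{prop}\label{prop:bounds}
There are constants $c,C,R_0$ such that $w\le C$ on $[0,\ell)$ and $w\ge c$ on $[R_0,\ell)$. Moreover, if $A<y\le x\le\ell-A-1$ and $W=(x,x+1]$, then
\begin{equation}\label{eq:prop}
(1-Ce^{-y})\,e^{\gamma(y)-\gamma(x+1)}\inf_Ww\le w(y)\le e^{\gamma(x+1)-\gamma(y)}\sup_Ww .
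\end{equation}
\end{prop}

\begin{prop}\label{prop:flat}
There is a function $\delta(R)$, tending to $0$ as $R\to\infty$, such that for all large $R$, all $\ell\ge4R$ and all $y,y'\in[R,\ell-R]$,
$$w(y')\le(1+\delta(R))\,w(y).$$
\end{prop}

\begin{prop}\label{prop:exit}
As $\omega\to0$, $w(\ell/2)$ converges to a limit in $(0,\infty)$.
\end{prop}

\begin{prop}\label{prop:entrance}
Suppose that $R>A+1$ is not an atom of $\nu_0$. Let $Y_0$ have law $\nu_\omega$, and let $\tau$ be the first time $j\ge1$ such that $Y_j\notin(A,R]$. Then
$$Q_R(\omega):=\EE\big[e^{\Theta(Y_\tau)};\ Y_0\le A,\ Y_\tau>R\big]$$
converges to a limit in $(0,\infty)$ as $\omega\to0$.
\end{prop}

These statements imply Theorem \ref{thm:Lif}. Indeed, Lemma \ref{lem:red} and the strong Markov property give
$$N(E)\,e^{\Theta(\ell)}=\EE\big[w(Y_\tau)e^{\Theta(Y_\tau)};\ Y_0\le A,\ Y_\tau>R\big].$$
On this event $Y_\tau\in(R,R+1]$. By Proposition \ref{prop:flat}, the right side is within a factor $1+\delta(R)$ of $w(\ell/2)Q_R(\omega)$. By Propositions \ref{prop:exit} and \ref{prop:entrance}, the upper and lower limits of $N(E)e^{\Theta(\ell)}$ lie in $(0,\infty)$, and their ratio is at most $(1+\delta(R))^2$. We let $R\to\infty$ and use \eqref{eq:Thetal}.

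\subsection{Proof of Proposition \ref{prop:bounds}.}
Start the chain at $y$, and let $\tau$ be its exit time from $(A,x]$. This time is finite almost surely, and $Y_\tau\in[0,A]\cup W$. Thus
$$f(y)=\EE[w(Y_\tau)h(Y_\tau);\ Y_\tau\in W].$$
By Lemma \ref{lem:barrier}, $h_+(Y_{j\wedge\tau})$ is a bounded supermartingale and $h_-(Y_{j\wedge\tau})$ is a bounded submartingale. On $W$ we have $e^{-\gamma(x+1)}h_-\le h\le e^{\gamma(x+1)}h_+$. Optional stopping yields
$$e^{-\gamma(x+1)}\Big(h_-(y)-\sup_{[0,A]}h_-\Big)\inf_Ww\le f(y)\le e^{\gamma(x+1)}h_+(y)\sup_Ww .$$
By \eqref{eq:back}, $\sup_{[0,A]}h_-\le Ce^{-y}h_-(y)$. This proves \eqref{eq:prop}.

On $(\ell-A-1,\ell)$ we have $h\asymp1$, and $f\asymp1$ by (E). Applying \eqref{eq:prop} with $x=\ell-A-1$ gives the two uniform bounds. \qed

\subsection{Proof of Proposition \ref{prop:flat}.}
We have $\gamma(\ell-R)-\gamma(R)\le4R^{-1/2}$. In view of \eqref{eq:prop}, it is enough to treat $y,y'\in W:=(\ell-R-1,\ell-R]$. Below, $o(1)$ refers to $R\to\infty$ and is uniform in $\ell\ge4R$ and in $y,y'\in W$.

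We freeze the parameters at $\ell-R$ and set
$$a:=a(\ell-R),\qquad \sigma:=\sigma(a)\sim2\kappa\log R,\qquad U:=\log^2R,\qquad m:=\lceil\sigma^3\rceil .$$
Under a measure $\widetilde\PP$, let $(V_j,V_j')_{j\le m}$ be i.i.d.\ pairs whose two marginals are the tilted law with parameter $a$. Let $Y$ start at $y$ and be driven by the $V_j$. Put
$$S_j:=\sum_{i\le j}(1-aV_i),\qquad T:=\inf\{j\le m:\ aV_j>U\},$$
with $\inf\emptyset=\infty$. Define $Y'$, $S'$ and $T'$ in the same way from $y'$ and the $V'_j$.

\begin{lem}\label{lem:frozen}
For $j\le m$ with $j<T$, we have $Y_j=y+S_j+o(1/\sigma)$. Moreover, uniformly over stopping times $\tau\le m$ of the sequence of pairs,
$$w(y)=\widetilde\EE[w(Y_\tau);\ T>\tau]+o(1).$$
The same statements hold for $Y'$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:step} and induction, before time $T$ the chain stays within distance $2mU$ of $\ell-R$. In this region $a(\cdot)=a(1+O(mU/R))$ and $\Theta'=\sigma+O(mU/R)$. So step $j$ equals $1-aV_j+O(mU^2/R)$. As $m$, $U$ and $\sigma$ are bounded by powers of $\log R$, we obtain the first claim, together with
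\begin{equation}\label{eq:frozen}
h(Y_j)=h(y)\,e^{\sigma S_j}(1+o(1)),\qquad j\le m,\ j<T.
\end{equation}

Define $\PP$ by $d\PP/d\widetilde\PP=e^{-\sigma S_m}$. Under $\PP$ the pairs are i.i.d., the $V_j$ have their original law, and $e^{\sigma S_j}$ is a martingale of mean one. The process $f(Y_{j\wedge T})$ is a martingale as well. Hence
$$f(y)=\EE[f(Y_\tau);\ T>\tau]+\EE[f(Y_T);\ T\le\tau].$$
By \eqref{eq:frozen}, the first term equals $(1+o(1))h(y)\widetilde\EE[w(Y_\tau);\ T>\tau]$.

At time $T$, the chain moves backwards by at least $U/2$, by Lemma \ref{lem:step} and monotonicity. Using $f\le Ch$, \eqref{eq:back} and \eqref{eq:frozen}, we bound the second term by
$$Ce^{-U/2}\sum_{j=1}^m\EE[h(Y_{j-1});\ T\ge j]\le Cme^{-U/2}h(y)=o(h(y)).$$
Since $w$ is bounded, the lemma follows.
\end{proof}

It remains to choose the pairs. Fix $\eta\in(0,1)$, and let $V$ and $V''$ be independent with the tilted law. Set $V':=V''$ if $\sigma a|V-V''|\le\eta$, and $V':=V$ otherwise. The condition is symmetric in $V$ and $V''$, so $V'$ also has the tilted law.

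For this choice, $G_j:=\sigma(y+S_j-y'-S_j')$ is a random walk with $|G_0|\le\sigma$. Its steps are symmetric and bounded by $\eta$. By Lemma \ref{lem:sigma}(ii), their variance tends to a positive limit. Since $\sigma=o(\sqrt m)$, the invariance principle for triangular arrays shows that, with probability $1-o(1)$, the walk visits both sides of $[\eta,2\eta]$ before time $m$. It cannot jump over this interval.

Let $\tau$ be the minimum of $m$ and of the hitting time of $[\eta,2\eta]$. By Lemma \ref{lem:sigma}(ii) again, $\widetilde\PP(T\wedge T'\le m)\le Cme^{-\sigma U/2}=o(1)$. Therefore, with probability $1-o(1)$, we have $T\wedge T'>\tau$ and
$$0\le Y_\tau-Y'_\tau\le3\eta/\sigma .$$
On this event $f(Y'_\tau)\le f(Y_\tau)$ and $h(Y_\tau)\le e^{4\eta}h(Y'_\tau)$, so that $w(Y'_\tau)\le e^{4\eta}w(Y_\tau)$. Lemma \ref{lem:frozen} now gives
$$w(y')\le e^{4\eta}w(y)+o(1).$$
As $w(y)\ge c$ and $\eta$ is arbitrary, the proof is complete. \qed

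\subsection{Proof of Proposition \ref{prop:exit}.}
We first show that $f(\ell-z)$ converges as $\omega\to0$, for every $z>0$ outside a countable set. The definition of $g_v$ gives $g_v^{-1}(\ell-x)=\ell-g_v(x)$. Consequently the chain started at $\ell-z$ satisfies $Y_m\ge\ell$ if and only if $z\le Z_m$, where
$$Z_m:=g_{V_1}\big(1+g_{V_2}(1+\cdots+g_{V_m}(1)\cdots)\big).$$
For fixed $m$, the variable $Z_m$ converges almost surely as $\omega\to0$. So, if $z$ avoids the atoms of all these limits, then $\PP(Z_m\ge z)$ converges for each $m$.

Let $R>z$ and $\ell>A+m+R$. A trajectory that reaches $[\ell,\infty)$ within $m$ steps has not visited $[0,A]$. By the strong Markov property and the monotonicity of $f$,
$$0\le f(\ell-z)-\PP(Z_m\ge z)\le f(\ell-R)+\PP\big(Y_j\in(\ell-R,\ell)\text{ for all }j\le m\big).$$
The first term on the right is at most $Ce^{-R}$, by Proposition \ref{prop:bounds} and \eqref{eq:back}. By (E), the second tends to $0$ as $m\to\infty$, uniformly in $\omega$. Hence $f(\ell-z)$ converges.

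Since $h(\ell-z)$ has a positive limit, $w(\ell-z)$ converges too. By Proposition \ref{prop:flat}, the ratio of the upper and lower limits of $w(\ell/2)$ is at most $(1+\delta(z))^2$, and $z$ can be taken arbitrarily large. The limit lies in $(0,\infty)$ by Proposition \ref{prop:bounds}. \qed

\subsection{Proof of Proposition \ref{prop:entrance}.}
By Lemma \ref{lem:nu}, for each $m$ the vector $(Y_0,\dots,Y_m)$ converges in distribution to the corresponding vector for the stationary limiting chain. Almost surely, that chain never takes the values $A$ and $R$. Moreover, $\Theta$ converges uniformly on $[0,R+1]$ to a continuous function. So the contribution of $\{\tau\le m\}$ to $Q_R(\omega)$ converges. By (E), the contribution of $\{\tau>m\}$ tends to $0$ as $m\to\infty$, uniformly in $\omega$. Thus $Q_R(\omega)$ has a finite limit.

By (E), the chain started in $[0,A]$ passes $R$ within $2R+1$ steps with probability at least $c(R)$. Decomposing according to the last visit to $[0,A]$ and using stationarity, we get
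$$\PP(Y_0\le A,\ Y_\tau>R)\ge\frac{c(R)\,\nu_\omega([0,A])}{2R+1}.$$
Hence the limit is positive. \qed

\section{General lamp groups: Proof of Theorem \ref{thm:K}}

The correspondence between wreath products and random operators is well known; see for instance \cite{GV}. We recall the form that we need.

\begin{lem}\label{lem:spectral}
With $V$ given by \eqref{eq:V}, we have $p_n=\int(1-\alpha E/2)^n\,dN(E)$.
\end{lem}

\begin{proof}
Let $(\zeta_y)_{y\in\ZZ}$ be independent copies of $\zeta$. Condition on the trajectory of the walker, and let $k_y$ be the number of lamp moves made at $y$. All lamps end at $e$ with conditional probability
$$\prod_yq^{*k_y}(e)=\EE\prod_y\zeta_y^{k_y}.$$
Summing over the trajectories that end at $0$ gives $p_n=\EE[P^n(0,0)]$, where
$$(P\varphi)_y:=\frac\alpha2(\varphi_{y+1}+\varphi_{y-1})+(1-\alpha)\zeta_y\varphi_y .$$
Now $P=1-\alpha H/2$, and $dN$ is the expected spectral measure of $H$ at the origin \cite{CL}.
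\end{proof}

\begin{lem}\label{lem:Laplace}
For large $t$, the minimum defining $\Psi(t)$ is attained at a unique point $E_t$, and
$$E_t\sim\Big(\frac{\pi\kappa\log t}{3t}\Big)^{2/3},\qquad \Psi(t)\sim(3\pi^2\kappa^2t)^{1/3}(\log t)^{2/3}.$$
Moreover, there is a constant $C\in(0,\infty)$ such that
$$\int_{[0,t^{-3/5}]}e^{-tE}\,dN(E)\sim C\,t^{1/6}(\log t)^{1/3}e^{-\Psi(t)}.$$
\end{lem}

\begin{proof}
We use the following estimates, which are proved in the appendix: as $E\to0$,
\begin{equation}\label{eq:Phi}
\Phi(E)\sim\frac{\pi\kappa\log(1/E)}{\sqrt E},\qquad \frac{E\Phi'(E)}{\Phi(E)}\to-\frac12,\qquad \frac{E^2\Phi''(E)}{\Phi(E)}\to\frac34 .
\end{equation}
Since $\Psi(t)=o(t)$, the minimizers tend to $0$, and $\Phi$ is strictly convex near $0$. The equation $t=-\Phi'(E_t)$ gives $tE_t\sim\Phi(E_t)/2$. Hence $\Psi(t)\sim\frac32\Phi(E_t)$, and the first two equivalents follow.

By Theorem \ref{thm:Lif} and an integration by parts, the integral equals
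$$(C+o(1))\,t\int_0^{t^{-3/5}}e^{-tE-\Phi(E)}\,dE+O(e^{-t^{2/5}}).$$
The function $tE+\Phi(E)$ is convex on the range of integration. Its second derivative is equivalent to $\frac34\Phi(E_t)/E_t^2$ whenever $E\sim E_t$. The associated Gaussian width is of order $E_t/\sqrt{\Phi(E_t)}=o(E_t)$. Laplace's method therefore applies, the tails being controlled by convexity. It gives
$$t\int_0^{t^{-3/5}}e^{-tE-\Phi(E)}\,dE\sim tE_t\sqrt{\frac{8\pi}{3\Phi(E_t)}}\;e^{-\Psi(t)}\sim\frac23\sqrt{\pi\Psi(t)}\;e^{-\Psi(t)}.\qedhere$$
\end{proof}

Take $t=\alpha n/2$. For $E\le t^{-3/5}$, we have $(1-\alpha E/2)^n=(1+o(1))e^{-tE}$ uniformly. The range $t^{-3/5}<E\le2/\alpha$ contributes at most $e^{-t^{2/5}}$ to the integral of Lemma \ref{lem:spectral}, which is negligible. It remains to consider the negative spectrum of $P$.

If $q^{*j}(e)=0$ for all odd $j$, then a return requires an even number of moves of each kind. So $p_n=0$ for odd $n$, the expected spectral measure of $P$ is symmetric, and the negative spectrum doubles the result for even $n$.

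Otherwise, $\varepsilon:=q^{*j}(e)>0$ for some odd $j$. Convolution by $q^{*j}$ is then $\varepsilon$ times the identity plus an operator of norm at most $1-\varepsilon$, so that $\zeta^j\ge-1+2\varepsilon$. The spectrum of $P$ is thus bounded away from $-1$, and its negative part contributes an exponentially small term.

In both cases, Theorem \ref{thm:K} follows from Lemma \ref{lem:Laplace}. \qed

\section{The group $\ZZ\wr\ZZ$: Proof of Theorem \ref{thm:ZZ}}

Here $V=2(1-\cos\theta)$ with $\theta$ uniform, and we can take $a_0=1$. In terms of the Bessel function $I_0$,
$$\Lambda(s)=e^{-2s}I_0(2s)=(4\pi s)^{-1/2}(1+O(1/s)).$$
So \eqref{eq:R} holds with $\kappa=\frac12$, and \eqref{eq:sigma} reads $2\sigma-\log(2\sigma)=\log(2\pi a)+O(1/a)$. Hence $\sigma(a)=\frac12\lambda(a)+O(1/a)$.

Let $\Phi_*$ be defined as $\Phi$, with $\lambda/2$ in place of $\sigma$. Substituting $\theta=\sqrt Ex$, we find
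$$\Phi(E)-\Phi_*(E)=2\int_0^{\pi/(2\sqrt E)}\Big(\sigma-\frac\lambda2\Big)\Big(1+\frac{\sin^2(\sqrt Ex)}E\Big)\,dx .$$
The integrand is $O(1/(1+x^2))$, so this difference has a finite limit as $E\to0$. The minimizers defining $\Psi(n/4)$ and $\Psi_*(n)$ both tend to $0$. Therefore $\Psi(n/4)-\Psi_*(n)$ has the same limit, and the first assertion follows from Theorem \ref{thm:K}.

To prove \eqref{eq:expansion}, write $\Phi(E)=\pi M(E)/(2\sqrt E)$ and $L=\log(1/E)$. Up to $o(1)$, $M(E)$ is the average over $\theta\in(0,\pi)$ of $\lambda=\log(2\pi a)+\log\lambda$, evaluated at $a=1+\sin^2\theta/E$. The average of $\log\sin^2\theta$ is $-\log4$, so the average of $\log(2\pi a)$ is $L+\log(\pi/2)+o(1)$. For fixed $\theta$, $\log(\lambda/L)$ tends to $0$. It is bounded where $\sin^2\theta\ge\sqrt E$, and is $O(\log L)$ on the remaining set, which has measure $O(E^{1/4})$. Thus
$$M(E)=L+\log L+\log(\pi/2)+o(1).$$

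For $t=n/4$, Lemma \ref{lem:Laplace} gives $E_t\sim(2\pi\log n/(3n))^{2/3}$. Whenever $E\sim E_t$, we therefore have $M(E)=M_n+o(1)$, where
$$M_n:=\frac23\Big(\log n+\frac12\log\log n+\frac12\log\frac\pi{12}\Big).$$
For a constant $M$, the minimum of $tE+\pi M/(2\sqrt E)$ is $3t^{1/3}(\pi M/4)^{2/3}$. It is attained at $(\pi M/(4t))^{2/3}$, which is equivalent to $E_t$ when $M=M_n$. Evaluating $tE+\Phi(E)$ at this point for the upper bound, and at $E_t$ for the lower bound, we obtain
$$\Psi(t)=3t^{1/3}\big(\pi(M_n+o(1))/4\big)^{2/3}.$$
This proves \eqref{eq:expansion}. \qed

\begin{rem}[Cogrowth]
Let $c_n$ be the number of reduced words of length $n$ in the standard generators that represent the identity of $\ZZ\wr\ZZ$. Then $c_n\sim\frac43\,3^np_{2n}$ along even $n$.

Indeed, $c_n=\int q_n(4-E)\,dN(E)$, where the non-backtracking polynomials $q_n$ are defined by $\sum_nq_n(x)z^n=(1-z^2)/(1-xz+3z^2)$. Partial fractions give $q_n(4-E)\sim\frac43\,3^ne^{-nE/2}$ uniformly for $0\le E\le(n/2)^{-3/5}$. They also give $|q_n(x)|\le Cn3^ne^{-cn^{2/5}}$ for $|x|\le4-(n/2)^{-3/5}$. The claim follows from Lemma \ref{lem:Laplace} and the symmetry of the spectrum.
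\end{rem}

\begin{rem}[The switch--walk--switch walk]
Consider the walk on $\ZZ\wr\ZZ$ which at each step changes the current lamp by $\pm1$, moves by $\pm1$, and changes the new lamp by $\pm1$. Along even $n$, its return probability is equivalent to $Cn^{1/6}(\log n)^{1/3}e^{-\Psi(n/2)}$, where $\Psi$ is built from $V=2\tan^2\theta$.

In this case the operator of Lemma \ref{lem:spectral} is $\zeta P_0\zeta$, where $P_0$ is the transition operator of simple random walk on $\ZZ$ and $\zeta_y=\cos\theta_y$. Let $\beta=1-E/2$ and $H_0=2-2P_0$. By Sylvester's law of inertia, the eigenvalues of $\zeta P_0\zeta$ above $\beta$ in a finite box are as many as the eigenvalues of $H_0+\beta V$ below $E$. Since $\beta H\le H_0+\beta V\le H$, their limiting proportion lies between $N(E-)$ and $N(E/\beta)$. By \eqref{eq:Phi} and Theorem \ref{thm:Lif}, which allows unbounded $V$, both bounds are equivalent to $Ce^{-\Phi(E)}$. One concludes as in Section 3.
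\end{rem}

\appendix
\section{Control of $\sigma$ and $\Phi$}

\begin{proof}[Proof of Lemma \ref{lem:sigma}]
Put $s=a\sigma$. The tilted law has density $e^{-sV}/\Lambda(s)$, and $\sigma u=sV$. Since $\Lambda$ is decreasing, $\sigma$ is nondecreasing in $a$, and so $s\to\infty$ as $a\to\infty$.

By \eqref{eq:R}, $-\log\Lambda(s)\sim\kappa\log s$. Hence $\sigma=-\log\Lambda(a\sigma)\sim\kappa(\log a+\log\sigma)$, which gives $\sigma\sim\kappa\log a$. For every $z<1$,
$$\langle e^{zsV}\rangle=\frac{\Lambda((1-z)s)}{\Lambda(s)}\longrightarrow(1-z)^{-\kappa}.$$
This proves (ii). It also shows that each moment $M_j:=\langle(sV)^j\rangle$ is bounded on $[a_0,\infty)$. In particular $\langle\xi\rangle=1-M_1/\sigma\to1$, which completes (i).

The number $\langle\xi\rangle$ is the derivative of the strictly convex function $\sigma\mapsto\sigma+\log\Lambda(a\sigma)$ at its positive zero. It is therefore positive, and $\sigma$ is smooth by the implicit function theorem. By continuity and (i), $\langle\xi\rangle$ is bounded below. Differentiation gives
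$$\dot\sigma=\frac{M_1}{\langle\xi\rangle},\qquad \dot M_j=\Big(1+\frac{\dot\sigma}\sigma\Big)\big(jM_j-M_{j+1}+M_1M_j\big).$$
So $M_j$, $1/\sigma$ and $1/\langle\xi\rangle$ are bounded and have bounded derivatives with respect to $\log a$. Both $\dot\sigma$ and $b$ are polynomials in these quantities, and (iii) follows.
\end{proof}

\begin{proof}[Proof of \eqref{eq:Phi}]
With $L=\log(1/E)$, we have $\Phi=e^{L/2}\Sigma(L)$, where
$$\Sigma(L):=\int_0^\pi\sigma(a_0+e^L\sin^2\theta)\,d\theta .$$
Lemma \ref{lem:sigma}(i) and dominated convergence give $\Sigma(L)\sim\pi\kappa L$. The first two derivatives of $\log(a_0+e^L\sin^2\theta)$ with respect to $L$ lie in $[0,1]$. So $\Sigma'$ and $\Sigma''$ are bounded, by Lemma \ref{lem:sigma}(iii). Therefore $\partial_L\Phi\sim\Phi/2$ and $\partial_L^2\Phi\sim\Phi/4$. It remains to note that $E\Phi'=-\partial_L\Phi$ and $E^2\Phi''=\partial_L^2\Phi+\partial_L\Phi$.
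\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} G.~K. Alexopoulos, \emph{Random walks on discrete groups of polynomial volume growth}, Ann. Probab. 30 (2002), 723--801.

\bibitem{BGT} N.~H. Bingham, C.~M. Goldie and J.~L. Teugels, \emph{Regular Variation}, Cambridge University Press, 1987.

\bibitem{BK} M. Biskup and W. K\"onig, \emph{Long-time tails in the parabolic Anderson model with bounded potential}, Ann. Probab. 29 (2001), 636--682.

\bibitem{CL} R. Carmona and J. Lacroix, \emph{Spectral Theory of Random Schr\"odinger Operators}, Birkh\"auser, 1990.

\bibitem{EG} A. Elvey Price and A.~J. Guttmann, \emph{Numerical studies of Thompson's group $F$ and related groups}, Internat. J. Algebra Comput. 29 (2019), 179--243.

\bibitem{GV} \L. Grabowski and B. Vir\'ag, \emph{Random walks on lamplighter groups and random Schr\"odinger operators}, preprint.

\bibitem{Ko} S. Kotani, \emph{On asymptotic behaviour of the spectra of a one-dimensional Hamiltonian with a certain random coefficient}, Publ. Res. Inst. Math. Sci. 12 (1976), 447--492.

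\bibitem{Li} I.~M. Lifshitz, \emph{The energy spectrum of disordered systems}, Adv. Phys. 13 (1964), 483--536.

\bibitem{LN} J.~M. Luck and Th.~M. Nieuwenhuizen, \emph{Lifshitz tails and long-time decay in random systems with arbitrary disorder}, J. Stat. Phys. 52 (1988), 1--22.

\bibitem{NL} Th.~M. Nieuwenhuizen and J.~M. Luck, \emph{Singular behavior of the density of states and the Lyapunov coefficient in binary random harmonic chains}, J. Stat. Phys. 41 (1985), 745--771.

\bibitem{Or} D.~S. Ornstein, \emph{Random walks. I}, Trans. Amer. Math. Soc. 138 (1969), 1--43.

\bibitem{PS} Ch. Pittet and L. Saloff-Coste, \emph{On random walks on wreath products}, Ann. Probab. 30 (2002), 948--977.

\bibitem{Re} D. Revelle, \emph{Heat kernel asymptotics on the lamplighter group}, Electron. Comm. Probab. 8 (2003), 142--154.

\bibitem{SZ} L. Saloff-Coste and T. Zheng, \emph{Large deviations for stable like random walks on $\ZZ^d$ with applications to random walks on wreath products}, Electron. J. Probab. 18 (2013).

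\bibitem{Sc} H. Schmidt, \emph{Disordered one-dimensional crystals}, Phys. Rev. 105 (1957), 425--441.

\bibitem{Si} B. Simon, \emph{Lifschitz tails for the Anderson model}, J. Stat. Phys. 38 (1985), 65--76.

\bibitem{Va} N.~Th. Varopoulos, \emph{Random walks on soluble groups}, Bull. Sci. Math. 107 (1983), 337--344.

\end{thebibliography}

\end{document}
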